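\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
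\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Jones quotients and minimal models]{The Jones quotients and the fields of the unitary minimal models.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $\ell\geq4$, the Jones quotients $Q_n(\ell)$ of the Temperley-Lieb algebras define a critical lattice model, that of Andrews, Baxter and Forrester. We prove that its local observables correspond exactly to the fields of the diagonal Virasoro minimal model of central charge $c=1-\frac{6}{\ell(\ell-1)}$. The observables are filtered by the rate of decay of their correlations, and the associated graded space is $\bigoplus_hL(c,h)\ot L(c,h)$. After multiplication by a pure power of the scale, the correlations of arbitrary local observables converge to those of the corresponding fields. Every field, primary or descendant, arises in this way. The cases $\ell=4$ and $5$ are the Ising and tricritical Ising models. The case $\ell=6$ gives the asymptotic formula $C|x|^{-4/15}$ for the spin correlation of the three-state Potts model.
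\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preamble}
The index theorem of Jones \cite{Jo} and the unitarity theorem of Friedan, Qiu and Shenker \cite{FQS} each single out a discrete series, labelled by an integer $\ell$. The first leads to the semisimple quotients $Q_n(\ell)$ of the Temperley-Lieb algebras, and the second to the Virasoro modules of central charge $c_\ell=1-\frac6{\ell(\ell-1)}$. Iohara, Lehrer and Zhang \cite{ILZ} determined the simple $Q_n(\ell)$-modules and their dimensions. Their motive was the question of how the second series emerges from the first as $n\to\infty$.

The expected answer is as follows. The algebras $Q_n(\ell)$ supply the weights of the critical height model of \cite{ABF}. Huse \cite{Hus} identified its scaling limit, on physical grounds, with the minimal model \cite{BPZ} of central charge $c_\ell$. In its strong form, this identification says that every function of finitely many heights converges, once rescaled, to a field of the minimal model, and that every field is so obtained. Particular observables have been proposed by Pasquier \cite{Pa}, Koo and Saleur \cite{KS}, and Ikhlef and Morin-Duchesne \cite{IM}.

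For the Ising model ($\ell=4$), the primary fields are treated in \cite{CHI} and the Virasoro generators in \cite{ZW,OS}. The correspondence for all local observables of that model was put forward as a conjecture by Gheissari, Hongler and Park \cite{GHP}; see also \cite{HKV}. Its analogue for the discrete Gaussian free field is proved in \cite{ABK}. These works rest on free fermions or bosons. Recently the related six-vertex height function and random-cluster interfaces have been shown to have conformally invariant limits \cite{DKLM,OA}. Such theorems determine macroscopic probabilities up to $o(1)$, whereas a field of dimension $\Delta$ is visible at distance $r$ only after cancellations of order $r^{-\Delta}$. We shall not use them.

The purpose of this work is to prove the strong form of the correspondence, in the plane and on cylinders and tori, for all $\ell\geq4$ (Theorem \ref{thm:main}).

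\subsection{The height model}
Fix $\ell\geq4$. Put $\gamma=\pi/\ell$, $\delta=2\cos\gamma$ and $[a]=\sin a\gamma/\sin\gamma$. A {\it path} is a sequence of heights $a_j\in\{1,\dots,\ell-1\}$ with steps $\pm1$. Take the paths of length $n$ as an orthonormal basis, and let $e_j$ be the operator which replaces $a_j$ by $a_j'$ with coefficient $\delta_{a_{j-1},a_{j+1}}([a_j][a_j'])^{1/2}/[a_{j-1}]$. The $e_j$ are self-adjoint, satisfy the Temperley-Lieb relations with $e_j^2=\delta e_j$, and generate $Q_n(\ell)$.

A {\it configuration} assigns a height $a_x$ to each $x\in\Z^2$, so that neighbouring heights differ by $1$ and $a_0$ is odd. A unit square, or {\it tile}, with heights $a,b,c,d$ in cyclic order has weight
\be\label{eq:tile}
\delta_{ac}\Big(\frac{[b][d]}{[a][c]}\Big)^{1/4}+\delta_{bd}\Big(\frac{[a][c]}{[b][d]}\Big)^{1/4}.
\ee
This is a matrix element of $1+e_j$, up to factors which cancel between adjacent tiles. The product of the weights defines an expectation $\E_{n,m}$ on the torus with even periods $n,m$. We obtain $\E_n=\lim_m\E_{n,m}$ on the cylinder and $\E=\lim_n\E_n$ in the plane; the limits exist by the description in \S\ref{ss:loops}.

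\begin{definition}
Let $\cA_r$ be the space of complex functions of the heights in the box $[-r,r]^2$. The elements of $\cA=\bigcup_r\cA_r$ are the {\it observables}. We write $O(x)$ for the translate of $O$ by $x\in2\Z^2$, and identify $\R^2$ with $\C$.
\end{definition}

\subsection{The minimal model}\label{ss:cft}
For $1\leq r\leq\ell-2$ and $1\leq s\leq\ell-1$ let
\[
h_{r,s}=\frac{(r\ell-s(\ell-1))^2-1}{4\ell(\ell-1)},\qquad\text{and put}\qquad
\F=\bigoplus_hL(c_\ell,h)\ot L(c_\ell,h),
\]
the sum being over the distinct weights $h=h_{r,s}$. Let $\F_\Delta$ be the eigenspaces of $D=L_0+\bar L_0$. The eigenvalues form a discrete set $\Sigma$, and $\Delta^+$ denotes the successor of $\Delta$ in $\Sigma$. We require three known results.

\smallskip
(F1) The simple Virasoro vertex algebras of the unitary discrete series are regular. Their modules form a modular tensor category, with the fusion rules of \cite{BPZ}. Products of intertwining operators converge, and continue analytically with monodromy given by the braiding \cite{Wa,DLM,Hu}.

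(F2) Let $M,M'$ be modules for the tensor square of such an algebra, with Virasoro fields $\omega(z),\bar\omega(z)$. Call a form $\Phi$ on $M'\times M$ {\it pointlike} if $(z-1)^N[\omega(z),\Phi]=(z-1)^N[\bar\omega(z),\Phi]=0$ for some $N$. By Dong's lemma a similar relation then holds for every vertex operator. The pointlike forms make up a weak module under the modes taken about $z=1$, and their evaluation is an intertwining map \cite{HL,Li}. By regularity, $\Phi$ is therefore a finite sum of terms $\mathcal Y(w,1)$, with $\mathcal Y$ an intertwining operator and $w$ a homogeneous vector in some $L(c,h)\ot L(c,\bar h)$. We call the $w$ the {\it components} of $\Phi$.

(F3) The space $\F$ is a full field algebra with a non-degenerate invariant form, in which every product allowed by the fusion rules occurs \cite{HK1}. Its elements, the {\it fields}, have single-valued correlation functions $\la v_1(z_1)\cdots v_k(z_k)\ra$ in the plane and on cylinders and tori, and those on tori are modular invariant \cite{HK2}. We always use the flat coordinate.
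\smallskip

Put $h_*=h_{2,2}=\frac3{4\ell(\ell-1)}$, the least positive weight, and let $\phi$ be the primary field of weights $(h_*,h_*)$ with normalised two-point function. By the fusion rules, $\phi$ generates $\F$ under operator products.

\subsection{The main result}

\begin{theorem}\label{thm:main}
There are subspaces $\cA^\Delta\subseteq\cA$ $(\Delta\in\Sigma)$, with $\cA^0=\cA$, and surjective linear maps $\iota_\Delta:\cA^\Delta\to\F_\Delta$ with kernel $\cA^{\Delta^+}$, which have the following property. Let $O_i\in\cA^{\Delta_i}$ and $v_i=\iota_{\Delta_i}(O_i)$. Let $r\to\infty$ and $x_i/r\to z_i$, where $z_1,\dots,z_k$ are distinct. Then
\[
r^{\Delta_1+\dots+\Delta_k}\,\E\big[O_1(x_1)\cdots O_k(x_k)\big]\longrightarrow\la v_1(z_1)\cdots v_k(z_k)\ra .
\]
The same holds on cylinders and tori whose periods are asymptotically proportional to $r$.
\end{theorem}

Thus an observable either has a non-zero field as its scaling limit, or has correlations which decay faster than every power.

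Sections \ref{s:tm}--\ref{s:vir} construct a Virasoro action on the states of low energy. Sections \ref{s:norm} and \ref{s:lim} introduce a seminorm for each scale, and show that sequences of observables whose seminorms grow polynomially converge to fields. Section \ref{s:filt} deduces the filtration, and \S\ref{s:scale} uses the gaps in $\Sigma$ to obtain pure powers.

Throughout, $C$ and $\eta$ denote large and small positive constants, which may change from line to line, and $\asymp$ means equality up to such constants. Lengths such as $\ep n$ are rounded to even integers.

\section{Transfer matrices.}\label{s:tm}

\subsection{Rows of tiles}
For even $n\geq4$, let $P_n$ be the span of the closed paths $(a_j)_{j\in\Z/n}$, and $P_n^\circ$ the span of those with $a_0$ odd. Put
\[
\kappa(k)=\frac{\sinh((\ell-1)\pi k/2)}{\sinh(\ell\pi k/2)\cosh(\pi k/2)},\qquad
\varrho(\theta)=\exp\Big(i\int_0^\infty\frac{\sin k\theta}k\,\kappa(k)\,dk\Big).
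\]
The function $\varrho$ is continued by the identity $\varrho(i\pi-\theta)\sinh\frac{i\pi-\theta}\ell=\varrho(\theta)\sinh\frac\theta\ell$. The operators
\[
S_j(\theta)=\varrho(\theta)+\varrho(i\pi-\theta)e_j
\]
are the usual solution of the Yang-Baxter equation \cite{Ba}, normalised so that $S(\theta)S(-\theta)=1$ and $S(\theta)^*=S(-\bar\theta)$. They are holomorphic and bounded for $-\frac\pi2\leq\im\theta\leq\frac{3\pi}2$. We have $S_j'(0)=i\sh_j$, where $\sh_j=\int_0^\infty\kappa-e_j/(\ell\sin\gamma)$. Put $H=\sum_j\sh_j$.

Give the two terms of \eqref{eq:tile} the coefficients $\varrho(\theta)$ and $\varrho(i\pi-\theta)$. A closed row of these tiles is an operator $T(\theta)$ on $P_n$. These operators commute, $T(\theta)^*=T(\bar\theta+i\pi)$, and $T(0)=\tau$ is the shift, with $\tau\sh_j\tau^{-1}=\sh_{j+1}$. Moreover
\be\label{eq:charges}
(\log T)'(0)=iH,\qquad(\log T)''(0)=\pm\sum_j[\sh_j,\sh_{j+1}].
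\ee
The transfer matrix of the height model is $T=T(i\pi/2)$, and its partition function is $Z(n,m)=\Tr_{P_n^\circ}T^m=Z(m,n)$.

The identity in the next lemma is the first relation of the fusion hierarchy \cite{KP}. For the use of the maximum principle, compare \cite{Le}.

\begin{lemma}\label{lem:row}
\begin{enumerate}
\item For $0\leq\im\theta\leq\pi$, an open row of tiles with prescribed corner heights has norm at most $C$, whatever its length.
\item For $|\im\theta|\leq\frac\pi2$ we have $T(\theta)T(\theta+i\pi)=1+Y(\theta)$, where $\|Y(\theta)\|\leq C|\tanh(\theta/2)|^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For real $\theta$ the row is a block of the unitary operator $S_n\cdots S_1$, up to bounded factors at the corners. On $\R+i\pi$ it is the mirror image of such a row. The three lines theorem gives (1).

A column of two tiles is the element $K=S_2(\theta)S_1(\theta+i\pi)$ of $Q_3(\ell)$. Put $K'=S_2(\theta+i\pi)S_1(\theta)$ and $p_j=1-e_j/\delta$. The Temperley-Lieb relations give $Ke_2=e_1e_2$, and the Yang-Baxter equation gives $p_1K=K'p_2=:F$. So a column is triangular for the decomposition of the two horizontal strands by $e$ and $p$. The first diagonal block moves a cup past a vertical strand, and contributes the identity to $T(\theta)T(\theta+i\pi)$. Hence $Y$ is a closed row of $n$ copies of $F$.

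Since $F(0)=p_1e_1=0$, the function $Y$ vanishes to order $n$ at $0$. If $\im\theta=-\frac\pi2$, then $K^*K'=1$, so that $F^*F=p_2$ and $\|Y\|\leq C$. Also $Y(\bar\theta)=Y(\theta)^*$. Now apply the three lines theorem to $Y(\theta)/\tanh^n(\theta/2)$.
\end{proof}

\subsection{A double commutator}
Following \cite{KS}, put $\cH_k=\frac n{2\pi}\sum_je^{2\pi ijk/n}\sh_j$ and $\cH=\cH_0$.

\begin{proposition}\label{prop:dc}
For $u,v\in\R+\frac{i\pi}2$ we have $\big\|[T(v),[T(u),\cH_k]]\big\|\leq Ck^2e^{-2|u-v|/\ell}$.
\end{proposition}
\begin{proof}
Let $t_j(u)$ be $T(u)$ with its $j$th tile differentiated. By the Yang-Baxter equation, $S_j$ interchanges the parameters of the tiles $j$ and $j+1$. Differentiating this gives Sutherland's relation \cite{Su}
\be\label{eq:suth}
[T(u),\sh_j]=\pm i\,(t_{j+1}(u)-t_j(u)),
\ee
which is an identity involving only those two tiles.

Likewise $R=S(u-v)$, acting on two horizontal strands, interchanges the parameters of the two tiles in a column. Differentiate this relation in $u$, multiply by $R^{-1}$, insert the result as the $j$th column of two rows, and carry $R$ round the cylinder. We obtain
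\[
[T(v),t_j(u)]=\pm(\Xi_j-\Xi_{j-1}),
\]
where $\Xi_j$ consists of the two rows with $R^{-1}R'$ inserted after column $j$. Now $R^{-1}R'$ is the sum of a scalar, which cancels, and of
\[
\frac e{\delta\ell}\Big(\coth\frac{i\pi+u-v}\ell+\coth\frac{i\pi-u+v}\ell\Big).
\]
By Lemma \ref{lem:row}(1) we may therefore take $\|\Xi_j\|\leq Ce^{-2|u-v|/\ell}$. Two summations by parts finish the proof.
\end{proof}

\subsection{Eigenvalues}
Let $\Lambda(\theta)$ be a joint eigenvalue of the $T(\theta)$, and $E$ the corresponding eigenvalue of $H$. Write $\Lambda(0)=\sigma e^{ip}$ with $\sigma=\pm1$ and $|p|\leq\frac\pi2$, and put $E'=-\log|\Lambda(i\pi/2)|$.

\begin{proposition}\label{prop:eig}
We have $E,E'\geq-C/n$. Suppose that $1/n\leq\ep\leq\eta$ and $\min(E,E')\leq\ep$. Then $E,p=O(\ep)$ and $(\log\Lambda)''(0)=ip+O(\ep^3)$, and for real $x$ with $e^{|x|}\leq\eta/\ep$,
\be\label{eq:eig}
\sigma\Lambda(\tfrac{i\pi}2+x)=\exp\big(-E\cosh x-p\sinh x+O(\ep^3e^{3|x|})\big).
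\ee
Consequently every eigenvalue satisfies
\be\label{eq:spec}
\min(E,1)+|p|\leq C(|E'|+1/n).
\ee
\end{proposition}
\begin{proof}
The function $\Lambda$ is $\varrho^n$ times a rational function of $e^{\theta/\ell}$. Its zeros $\theta_k=x_k+iy_k$ with $0<y_k<\pi$ are finite in number and symmetric under $y\mapsto\pi-y$. On both edges of the strip, $\log|\Lambda|^2=f(x):=\log(1+Y(x))$. The Poisson-Jensen formula gives
\be\label{eq:pj}
\Lambda(\theta)=\pm\prod_k\tanh\frac{\theta-\theta_k}2\;\exp\Big(\frac1{2\pi i}\int_\R\frac{f(x)\,dx}{\sinh(x-\theta)}\Big).
\ee
Hence
\[
E=\sum_k\frac{\cosh x_k\sin y_k}{|\sinh\theta_k|^2}-\int\frac{f(x)\cosh x}{2\pi\sinh^2x}dx,\qquad
E'=\sum_k\operatorname{artanh}\frac{\sin y_k}{\cosh x_k}-\int\frac{f(x)\,dx}{2\pi\cosh x}.
\]
By Lemma \ref{lem:row}(2), the positive part of $f$ contributes $O(1/n)$ to each integral. This proves the lower bounds. It also shows that under our hypothesis
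\[
\sum_ke^{-|x_k|}\sin y_k+\int e^{-|x|}|f(x)|\,dx\leq C\ep.
\]

A zero with $e^{|x_k|}\leq2\eta/\ep$ thus has $\sin y_k\leq C\eta$. One of $\theta_k$ and $\theta_k-i\pi$ then lies within $\frac\pi3$ of $\R$, where $|Y|\leq C\exp(-ne^{-|x_k|}/2)<1$ if $\eta$ is small. This contradicts $1+Y=0$, so there are no such zeros. Using Lemma \ref{lem:row}(2) again for $e^{|x|}\leq2\eta/\ep$, we obtain
\[
\sum_ke^{-3|x_k|}\sin y_k+\int e^{-3|x|}|f(x)|\,dx\leq C\ep^3.
\]

Expand the logarithms of the factors in \eqref{eq:pj} in odd powers of $e^{\pm(\theta-\theta_k)}$. By the symmetry of the zeros, only the imaginary parts of the $e^{\mp j\theta_k}$ survive, and these are at most $je^{-j|x_k|}\sin y_k$. Replace the kernel by $\pm2e^{\pm(\theta-x)}$ for $\pm x>0$. This gives
\[
\log(\pm\Lambda(\theta))=ip_+e^\theta-ip_-e^{-\theta}+O(\ep^3e^{3|\re\theta|}),
\]
with real $p_\pm=O(\ep)$. The estimate holds on the stated part of the middle line. It also holds at $\theta=0$, with two derivatives, since $f$ is exponentially small near the pole of the kernel and vanishes there to order $n$. Thus $p_+-p_-$ and $p_++p_-$ equal $p$ and $E$ up to $O(\ep^3)$, and the assertions follow.
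\end{proof}

\section{Ground states.}\label{s:bethe}

Let $W_n(w)$ have as basis the planar pairings of $n$ points on the boundary of a punctured disc. The $e_j$ and $T(\theta)$ act by concatenation. A closed loop counts $w$ if it encircles the puncture, and $\delta$ otherwise. Placing the vector $(\sin sa\gamma)_a$ at the puncture defines a homomorphism $W_n(2\cos s\gamma)\to P_n$, under which inner products are computed by counting loops \cite{Pa,PS}.

Let $1\leq s\leq\ell/2$, so that $w=2\cos s\gamma\geq0$. The matrix $\sum e_j$ is non-negative and irreducible, except that for $w=0$ it has two irreducible blocks, which $\tau$ interchanges. So it has a unique positive $\tau$-invariant eigenvector. The image of this vector in $P_n$ is a non-zero joint eigenvector. Its $T$-eigenvalue $\Lambda_s$ is the spectral radius of $T$ on $W_n(w)$, and $\Lambda_1=\|T\|$.

\begin{proposition}\label{prop:gs}
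As $n\to\infty$, we have $-\frac n{2\pi}\log\Lambda_s\to2h_{s,s}-c_\ell/12$.
\end{proposition}

The value is that found in \cite{KBP}. The proof combines the continuity method of \cite{YY} with the counting function of \cite{DV}.

\begin{proof}
Let $E$ be the least eigenvalue of $H$ on $W_n(2\cos\alpha)$. By Proposition \ref{prop:eig}, it is enough to show that, uniformly for $0\leq\alpha<\frac\pi2$,
\be\label{eq:gs}
\frac{nE}{2\pi}\to(1-g)\frac{\alpha^2}{\pi^2}-\frac1{12},\qquad\text{where }g=\frac{\ell-2}{2(\ell-1)}.
\ee
On this module $H$ has the characteristic polynomial of the twisted XXZ chain with $N=n/2$ reversed spins \cite{PS,MS}. For $x_1<\dots<x_N$ put
\[
\zeta(x)=n\vartheta_1(x)-\sum_k\vartheta_2(x-x_k)+2\alpha,\qquad\vartheta_j(x)=2\arctan\Big(\tanh\frac x\ell\,\cot\frac{j\gamma}2\Big).
\]
If $\zeta(x_j)=(2j-N-1)\pi$ for all $j$, then the Bethe vector, if non-zero, has eigenvalue $E_B=n\int_0^\infty\kappa-\sum\vartheta_1'(x_k)$. Put $\beta(x)=\zeta(x)/2\pi-\frac12\sum\sgn(x-x_k)$, and call the solution {\it regular} if $|\beta|\leq\frac12$. Note that $\beta(\pm\infty)=\beta_0:=\alpha/\pi$.

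The Fourier transform of $\vartheta_j'$ is $2\pi\sinh((\ell-j)\pi k/2)/\sinh(\ell\pi k/2)$. Solving the definition of $\zeta$ in terms of $\beta$, we find
\be\label{eq:ddv}
\zeta=\frac1{\pi\cosh}*F,\qquad F=N\pi\sgn+2\alpha(1-g)+2\pi K*\beta,\qquad E_B=\int\beta\,\frac{\tanh}{\cosh}.
\ee
Here $K\geq0$ has Fourier transform $\sinh((\ell-2)\pi k/2)/2\sinh((\ell-1)\pi k/2)$, and has mass $g$.

For a regular solution, $|F-N\pi\sgn|\leq2\alpha(1-g)+\pi g<\pi$. Hence $|\zeta|<(N+1)\pi$, and the roots lie in a compact set depending only on $n$ and $\alpha$. Moreover, for $|y|\leq(N-1)\pi$,
\[
\frac d{dx}\big((\zeta(x)-y)\cosh x\big)=\frac1\pi\int\frac{(F(t)-y)\sinh t}{\cosh^2(x-t)}\,dt>0.
\]
So $\zeta$ meets the odd multiples of $\pi$ only at the roots, and $\zeta'(x_j)>0$. The Jacobian of the equations is $\zeta'(x_j)\delta_{jk}+\vartheta_2'(x_j-x_k)$. It is positive definite, because $\vartheta_2'$ has non-negative Fourier transform.

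Now let $\ell$ vary in $[2,\infty)$. The previous paragraph shows that regular solutions persist under small changes of $\ell$, and under limits. At $\ell=2$ we have $\vartheta_2=0$, and there is a regular solution, whose Bethe vector is the non-degenerate ground state of free fermions. It continues analytically to all $\ell$. The analytic functions $E_B$ and $E$ agree for $\ell$ near $2$, and hence everywhere.

Put $G=\frac1{\pi\cosh}*K$. By \eqref{eq:ddv}, $\zeta'=n/\cosh+2\pi G'*\beta$, and the last term is bounded. Hence $\beta\to0$ and $\beta^2\to\frac1{12}$ weakly as $n\to\infty$. Also
\[
nE=\int\beta\zeta'\tanh-2\pi\int\beta\,(G'*\beta)\tanh.
\]
The function $\beta^2$ is continuous, with derivative $\beta\zeta'/\pi$. So the first integral is $2\pi\beta_0^2-\pi\int\beta^2/\cosh^2$, which tends to $2\pi(\beta_0^2-\frac1{12})$. Put $b=\beta-\beta_0$, which decays at infinity. Since $G'$ is odd, the second integral is
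\[
-\beta_0\int\frac{G*b}{\cosh^2}+\frac12\iint(\tanh x-\tanh y)\,G'(x-y)\,b(x)b(y)\,dx\,dy.
\]
This tends to $2g\beta_0^2-g\beta_0^2$, which proves \eqref{eq:gs}.
\end{proof}

\section{Estimates from the loop model.}\label{s:loops}

\subsection{Loops}\label{ss:loops}
Expanding the weights \eqref{eq:tile} gives configurations of loops, each loop having weight $\delta$ \cite{Pa}. They are the interfaces of the critical random-cluster model with cluster weight $\delta^2\in[2,4)$. On a torus these statements hold up to a factor bounded above and below.

Given the loops, the height is constant on each region between them. In the plane and on the cylinder, the heights form a stationary Markov chain on the tree of regions, with prescribed parity and transition probabilities $[b]/\delta[a]$. On a torus the same transitions apply inwards across contractible loops. Pasquier's {\it order parameter}
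\[
\vp_s=\frac{\sin sa_0\gamma}{\sin a_0\gamma}\qquad(2\leq s\leq\ell/2)
\]
is an eigenfunction of the chain, with eigenvalue $\lambda=\cos s\gamma/\cos\gamma\in[0,1)$.

By a {\it ring} we mean an annulus with radii $r$ and $2r$, or a band of height comparable to $n$ round the cylinder or torus. We use the following standard consequences of the crossing estimates of \cite{DST}; see also \cite{DM,DMT}. They are uniform in the boundary conditions.

\smallskip
(R1) Given everything outside a ring, a loop goes round it with probability at least $\eta$.

(R2) If events $A,B$ are separated by a ring, then $\Pb(A\cap B)\asymp\Pb(A)\Pb(B)$. If they are separated by $k$ disjoint rings, the ratio is $1+O(e^{-\eta k})$.

(R3) The number of disjoint arcs of loops which cross an annulus with radii $r$ and $2r$ has exponential tails, given everything outside the concentric disc of radius $4r$.

\subsection{The partition function}

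\begin{proposition}\label{prop:Z}
For $m\geq2n$ we have $Z(n,m)=\Lambda_1^m(1+O(e^{-\eta m/n}))$. Moreover $Z(n,m)\asymp1$ whenever $m\asymp n$.
\end{proposition}
\begin{proof}
Call a loop configuration in a band of height $n$ {\it good} if a loop goes round the band. No other loop can cross a good band. So the weight of a cyclic sequence of good bands has the form $\prod M(\xi_i,\xi_{i+1})$, for a positive matrix $M$. We have $Z(n,2kn)\geq\eta\Tr M^{2k}$, and $\Tr M^2\geq\eta Z(n,2n)$ by (R1).

On the cylinder, the probability that three consecutive bands are good, the outer two being $\xi$ and $\xi'$, is $M^2(\xi,\xi')$ times a function of $\xi$ and a function of $\xi'$. By (R1) and (R2) it is $\asymp\Pb(\xi)\Pb(\xi')$. So $M^2$ is comparable, entry by entry, with a matrix of rank one, and $\Tr M^{2k}\geq(\eta\Tr M^2)^k$. Letting $k\to\infty$ gives $Z(n,2n)\leq C\Lambda_1^{2n}$.

Next take functions of the heights on two rows at distance $m$. Except with probability $O(e^{-\eta m/n})$, the rows are separated by $\eta m/n$ loops. Given the loops, the two functions are then independent up to $O(e^{-\eta m/n})$. With a similar exception, the conditional mean of each is determined by the loop configuration within distance $m/3$ of its row. By (R2) the covariance is $O(e^{-\eta m/n})$. So all other eigenvalues of $T^2$ on $P_n^\circ$ are at most $\Lambda_1^2e^{-\eta/n}$, and the first assertion follows.

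For the second, use Proposition \ref{prop:gs} and the inequalities $\Lambda_1^m\leq Z(n,m)\leq\Lambda_1^{m-m'}Z(m',n)$, with $m'=\min(m,n/2)$.
\end{proof}

\subsection{Order parameters}
Let $g_s(r)$ be the mean of $\lambda^N$, where $N$ is the number of loops which surround $0$ within distance $r$ in the plane.

\begin{proposition}\label{prop:op}
\begin{enumerate}
\item For $r\leq R$ we have $g_s(r)\leq C(R/r)^{1/2}g_s(R)$.
\item If $n,m$ and the distances between $x_1,\dots,x_k$ are at least $r$, then $|\E_{n,m}\prod\vp_s(x_i)|\leq C^kg_s(r)^k$.
\item $\E_n[\vp_s(0)\vp_s(x)]\asymp g_s(\min(|x|,n))^2\,(\Lambda_s/\Lambda_1)^{|\im x|}$.
\item $\E_{n,m}[\vp_s(0)\vp_s(x)]/\E_n[\vp_s(0)\vp_s(x)]\to1$ uniformly as $|x|/\min(n,m)\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The left side of (3) is a constant times the mean of $\lambda^N$, where $N$ now counts the loops separating $0$ from $x$. Divide the cylinder into a chain of regions $A_1,A_2,\dots$, each separating $0$ from $x$. These are dyadic annuli about $0$, bands of height $n$ if $|x|$ is large enough, and dyadic annuli about $x$, together with at most two junction regions, each containing a ring. Let $N_{ij}$ count the separating loops contained in $A_i\cup\dots\cup A_j$, and let $f(i,j)$ be the mean of $\lambda^{N_{ij}}$. We claim that
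\be\label{eq:qm}
f(i,j+1)\asymp f(i,j),\qquad f(i,k)\asymp f(i,j)f(j+1,k).
\ee
For $\lambda=0$, the number $f(i,j)$ is comparable to the probability of an open crossing, by self-duality. Then \eqref{eq:qm} is the usual quasi-multiplicativity of that probability. Suppose $\lambda>0$.

The number of separating loops which meet $A_j$ is at most a variable $W_j$, determined by $A_{j-1}\cup A_j\cup A_{j+1}$. Namely, if $r$ is the scale of $A_j$, then $W_j$ counts disjoint arcs of diameter $\eta r$ in a suitable set of diameter $Cr$. We bound its tail as in \cite{Ai}. Cover the set with $O(q^2)$ annuli of size $r/q$. Each arc crosses at least $\eta q$ of them. By (R3) and H\"older's inequality, $\Pb(W_j>K)\leq\exp(Cq^2-\eta qK)$. Taking $q$ to be a small multiple of $K$ gives $\Pb(W_j>K)\leq Ce^{-\eta K^2}$.

By (R2) we now have
\[
f(i,j+1)\geq\lambda^K\big(f(i,j)-Ce^{-\eta K^2}f(i,j-2)\big).
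\]
For a large fixed $K$, induction on $j$ gives $f(i,j+1)\geq\frac12\lambda^Kf(i,j)$. The same holds at the other end of the chain. Likewise $f(i,k)\leq Cf(i,j-1)f(j+1,k)$, and
\[
f(i,k)\geq\lambda^K\big(\eta f(i,j-1)f(j+1,k)-Ce^{-\eta K^2}f(i,j-3)f(j+3,k)\big).
\]
With a larger $K$, this proves \eqref{eq:qm}.

By \eqref{eq:qm} and Fekete's lemma, $M$ consecutive bands contribute a factor $\asymp e^{-\mu M}$, for some $\mu$ depending on $n$. For fixed $n$, the mean of $\lambda^N$ is a matrix element of $(T/\Lambda_1)^{|\im x|}$ on $W_n(2\cos s\gamma)$ between non-negative vectors. So $e^{-\mu}=(\Lambda_s/\Lambda_1)^n$, which proves (3).

For (1), by \eqref{eq:qm} in the plane it suffices to show that an annulus with radii $r,R$ has an open crossing with probability $p\geq\eta(r/R)^{1/2}$. With probability $\eta$ an interface crosses a square of side $CR$, and so passes through one of $O(R/r)$ discs of radius $r$ on its middle line. It then gives both an open and a dual crossing of the annulus about that disc. By the FKG inequality, $p^2\geq\eta r/R$.

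Given the loops, the mean of $\prod\vp_s(x_i)$ is at most $C^k\prod\lambda^{N_i}$ in absolute value, where $N_i$ counts the loops surrounding $x_i$ within distance $r/8$. With (R2) this proves (2).

For (4), put $\ep=|x|/\min(n,m)$. Except with probability $O(\ep^\eta)$, there are $\eta\log(1/\ep)$ loops surrounding both points between the radii $4|x|$ and $|x|/\sqrt\ep$. The heights inside them are then stationary up to $O(\ep^\eta)$. By (R2) and the conditional bound just used, the two expectations differ by $O(\ep^\eta g_s(|x|)^2)$. Now use (3).
\end{proof}

\section{The Virasoro algebra.}\label{s:vir}

\subsection{Matrix elements}
For a unit joint eigenvector $a\in P_n$, put $\cE_a=nE/2\pi$ and $\cS_a=np/2\pi\in\Z$.

\begin{proposition}\label{prop:me}
Let $k\neq0$.
\begin{enumerate}
\item $\|\cH_kb\|\leq C(|k|+|\cE_b|)^C$.
\item If $k,\cE_a,\cE_b$ are bounded, then $\big((\cE_a-\cE_b)^2-k^2\big)\la a,\cH_kb\ra=O(n^{-\eta})$.
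\item If $k,\cE_b$ are bounded and $K$ is large enough, the part of $\cH_kb$ with $\cE>K$ tends to $0$ as $n\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $R\geq1$ let $d_\pm$ be the difference of the eigenvalues of $T(\frac{i\pi}2\pm\log R)$ on $a$ and $b$. Proposition \ref{prop:dc} gives
\be\label{eq:bes}
\sum_a|d_+d_-|^2|\la a,\cH_kb\ra|^2\leq Ck^4R^{-8/\ell},\qquad\sum_a|d_\pm|^4|\la a,\cH_kb\ra|^2\leq Ck^4.
\ee
Suppose that $|k|,|\cE_a|,|\cE_b|\leq K$, that $KR\leq\eta n$, and that $\la a,\cH_kb\ra\neq0$. Then $\sigma_a=\sigma_b$ and $\cS_a=\cS_b-k$, and by \eqref{eq:eig},
\be\label{eq:d}
|d_\pm|\asymp\frac Rn\Big|(\cE_a-\cE_b)(1+R^{-2})\mp k(1-R^{-2})+O(K^3R^2/n^2)\Big|.
\ee

(1) Put $K_0=10(|k|+|\cE_b|)$. As $\|\cH_k\|\leq Cn^2$, we may assume $K_0\leq n^{1/3}$. Fix a small $\ep$ and divide the spectrum into three ranges.

For $\cE_a\leq K_0$ take $R=\eta n/K_0^2$. One of $|d_\pm|$ is at least $\eta K_0^{-2}$, so this part of $\cH_kb$ has norm at most $CK_0^6$.

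For $K/2<\cE_a\leq K$, where $K_0\leq K\leq\ep n$, take $R=\eta n/K$. Both $|d_\pm|$ are bounded below, so this part has norm at most $Ck^2(K/n)^{4/\ell}$. The sum over dyadic $K$ is at most $Ck^2\ep^{4/\ell}$.

For $\cE_a>\ep n/2$ take $R=1$. Then $|d_\pm|$ is bounded below by \eqref{eq:spec}, so this part has norm at most $C_\ep k^2$.

(2) Take $R=n^{1-\eta}$ in \eqref{eq:bes} and \eqref{eq:d}, and use (1).

(3) As $\ep$ is arbitrary, only the third range remains to be treated. Put $y_j=[e_j,[e_{j+1},e_{j+2}]]$. The Temperley-Lieb relations give
\[
\Big[\sum_ie_i,[e_j,e_{j+1}]\Big]=2(e_{j+1}-e_j)+y_{j-1}-y_j.
\]
Hence $X=[H,[H,\cH_k]]$ is a sum of $n$ terms of bounded range, each of norm $O(1/n)$. So $\|X\|\leq C$ and $\|[X^*,[H,X]]\|\leq C/n$. The mean of this double commutator in $b$ is
\[
\la Xb,(H-E_b)Xb\ra+\la X^*b,(H-E_b)X^*b\ra,
\]
and $H-E_b\geq-C/n$. The part of $Xb$ in the third range is therefore $O(n^{-1/2})$, and so is that of $\cH_kb$.
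\end{proof}

\subsection{The limit module}
Fix a sequence of even integers $n\to\infty$. Limits will be taken along a free ultrafilter, so that all bounded sequences converge. Let $V$ be the space of bounded sequences of vectors in $P_n^\circ$ whose spectral support for $\cH$ is bounded, modulo null sequences.

By Propositions \ref{prop:eig} and \ref{prop:Z}, $V$ is an orthogonal sum of finite dimensional eigenspaces of $\cH$, on which $\cS$ acts. The lowest is spanned by one unit vector $\Omega$, with eigenvalue $-c_\ell/12$. For even $x,y=O(n)$, the operator $\tau^xT^y$ becomes $\exp(2\pi(ix\cS-y\cH)/n)$. When $y\asymp n$, the states of large energy have uniformly small trace, by \eqref{eq:spec}. Interchanging the periods of the torus, as Cardy does \cite{Ca}, gives
\be\label{eq:cardy}
Z(t):=\Tr_Ve^{-2\pi t\cH}=\lim Z(n,tn)=e^{\pi c_\ell/6t}\big(1+O(e^{-\eta/t})\big)\qquad(t\to0).
\ee

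By Proposition \ref{prop:me}, the $\cH_k$ act on $V$, and their commutators are the limits of the lattice commutators. For $k\neq0$ we may write $\cH_k=L_k+\bar L_{-k}$, where $L_k$ lowers $\cH$ by $k$ and $\bar L_{-k}$ raises it by $k$. The following is a form of the prediction of Koo and Saleur \cite{KS}.

\begin{theorem}\label{thm:vir}
The $L_k$ and $\bar L_k$ generate two commuting Virasoro algebras. The space $V$ is an orthogonal sum of modules $L(c,h)\ot L(c,\bar h)$, where $c=c_{\ell'}$ for some $3\leq\ell'\leq\ell$. On each summand, $\cS=L_0-\bar L_0$ and $\cH=L_0+\bar L_0+B$ for some scalar $B$.
\end{theorem}
\begin{proof}
With $q=e^{2\pi i/n}$ we have
\be\label{eq:comm}
[\cH_k,\cH_l]=\Big(\frac n{2\pi}\Big)^2(q^l-q^k)\sum_jq^{j(k+l)}[\sh_j,\sh_{j+1}].
\ee
So on $V$, if $k+l\neq0$,
\[
[\cH_k,\cH_l]=\frac{k-l}{k+l}[\cH_{k+l},\cH]=(k-l)(L_{k+l}-\bar L_{-k-l}).
\]
Separate the terms by their effect on $\cH$. For non-zero $k\neq\pm l$ we get $[L_k,L_l]=(k-l)L_{k+l}$, the same relation for $\bar L$, and $[L_k,\bar L_l]=0$. The last relation extends to $k=\pm l$, since each $L_k$ is a commutator of others.

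By the Jacobi identity, $[L_k,L_{-k}]-k(\cH+\cS)$ is central, and is a combination of $k$ and $k^3$. With $L_0=\frac12[L_1,L_{-1}]$ we obtain the Virasoro relations, with a central operator $c$, and $2L_0-\cH-\cS$ is central. The same applies to $\bar L$.

By \eqref{eq:charges}, \eqref{eq:comm} and Proposition \ref{prop:eig}, $[\cH_k,\cH_{-k}]=\pm2k\cS$. Taking $k=1,2$ gives $c=\bar c$ and $L_0-\bar L_0=\pm\cS$. Commuting with the $\cH_k$ shows that the sign is $+$, unless both sides vanish.

The representation is unitary and $\cH$ is bounded below, so it is a sum of simple highest weight modules. As $t\to0$, the logarithm of the trace of $e^{-2\pi t\cH}$ on a summand is $(\pi\min(c,1)/6+o(1))/t$. By \eqref{eq:cardy}, $c\leq c_\ell<1$. Now apply \cite{FQS}.
\end{proof}

The sum of the summands with given $(c,B)$ will be called a {\it block}. It is a finite sum, since only finitely many weights are possible.

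\section{Seminorms on observables.}\label{s:norm}

The seminorms below are those which occur in chessboard estimates \cite{FILS}. The {\it mirror image} of an observable in a lattice line is understood to include complex conjugation. A {\it slab} is the operator on $P_n^\circ$ given by consecutive rows of tiles, with some observables inserted.

\begin{definition}
For $O\in\cA_r$, tile the torus with periods $4r,4r$ by the box $[-r,r]^2$ and its three images under reflection in its sides. Let $O',O'',O'''$ be the corresponding images of $O$, and put
\[
\|O\|_r^4=Z(4r,4r)\,\E_{4r,4r}[O\,O'O''O'''].
\]
\end{definition}

Thus $\|O\|_r^2$ is the Hilbert-Schmidt norm of the slab of height $2r$ on $P_{4r}^\circ$ which contains $O$ and its mirror image. Two applications of the Cauchy-Schwarz inequality show that $\|\cdot\|_r$ is a seminorm. It is invariant under the symmetries of the square, and $\|1\|_r\asymp1$.

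\begin{lemma}\label{lem:slab}
\begin{enumerate}
\item Let $n\geq4r$. A slab of height $2r$ containing $O_1,\dots,O_k$, in non-overlapping boxes of radius $r$, has norm at most $C\prod\|O_i\|_r$.
\item If $|x|+r\leq R/2$, then $\|O(x)\|_R\leq C\|O\|_r$.
\item Fix $k$. If the distances between $x_1,\dots,x_k$ are at least $Cr$, then $|\E\prod O_i(x_i)|\leq C\prod\|O_i\|_r$. The same holds on cylinders, and on tori of bounded shape, with periods at least $Cr$. In particular $\|\prod O_i(x_i)\|_R\leq C\prod\|O_i\|_r$ if also $R\geq Cr$ and $|x_i|\leq R/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Adding the observable $1$ if necessary, we may assume $k\geq2$. Let $X$ be the slab. Then $\Tr(X^*X)^N$ is a sum over a torus of height $4rN$. Read by columns, it is
\[
\Tr(X_1T^{d_1}\cdots X_kT^{d_k})\leq e^{Cn/rN}\prod\|X_i\|_{HS},
\]
where the column $X_i$ contains $2N$ alternately reflected copies of $O_i$. Now $\|X_i\|_{HS}^2$ is a sum over a torus of width $4r$. Read by rows, it is the trace of the $N$th power of a positive operator of trace $\|O_i\|_r^4$. So it is at most $\|O_i\|_r^{4N}$. Take $2N$th roots and let $N\to\infty$.

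(2) The torus which defines $\|O(x)\|_R$ consists of two slabs as in (1), and at least $2R$ further rows. Use H\"older's inequality and Proposition \ref{prop:Z}.

(3) Choose $R\in[4r,Cr]$ so that any two of the $\im x_i$ differ by less than $R/4$ or by more than $4R$. The observables then lie in boxes of radius $R$ within disjoint slabs. Apply (1) and (2).
\end{proof}

There is a converse to (1). It uses analytic continuation in two directions in turn, in the manner of Osterwalder and Schrader \cite{OSc}.

\begin{lemma}\label{lem:prop}
Let $R\to\infty$, and let $O\in\cA_{R/20}$ depend on $R$, with $\|O\|_{R/20}\leq C$. Suppose that the slab of height $R$ on $P_{4R}^\circ$ with $O$ at its centre tends to $0$ in norm. Then $\|O\|_R\to0$.
\end{lemma}
\begin{proof}
Put $n=4R$. In the torus which defines $\|O\|_R^4$, move the upper two observables horizontally by $\xi n$, and move $O$ vertically by $\zeta n$. Call the resulting sum $F(\xi,\zeta)$.

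Read the torus by rows, and write an even shift $\tau^x$ as $e^{ixp}$. By Lemma \ref{lem:slab}(1), \eqref{eq:spec} and Proposition \ref{prop:Z}, $F(\xi,0)$ extends to a uniformly bounded holomorphic function on $|\im\xi|<\eta$.

Let $\xi\in[0.2,0.3]$. The four observables now lie in disjoint columns. Reading by columns, we see that $F(\xi,\zeta)$ extends in the same way to $|\im\zeta|<\eta$.

If also $\zeta\in[0.2,0.3]$, then $O$ is alone in a horizontal slab of height $R$, so that $F\to0$. By Montel's theorem and the identity theorem, $F(\xi,0)\to0$ for $\xi\in[0.2,0.3]$. By the same argument, $F(0,0)\to0$.
\end{proof}

We shall also regard an operator inserted in a row, or a modified tile, as an observable. To do so, surround it by a box of side at least $\ell$, and take the ratio of the partition functions with and without the insertion, as a function of the boundary heights. The denominator does not vanish, since every closed path on the boundary of such a box extends inside. The choice of box is immaterial as long as it avoids the other observables present. In particular, every element of $Q_n(\ell)$ defines an observable.

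\section{Limits of observables.}\label{s:lim}

\subsection{Tempered sequences}

\begin{definition}
A sequence of observables $O\in\cA_{o(n)}$ is {\it tempered at scale $n$} if there are $C$ and $d$ such that $\lim\|O\|_{\ep n}\leq C\ep^{-d}$ for $0<\ep\leq1$.
\end{definition}

The notion is unchanged if $n$ is replaced by a comparable sequence. By Proposition \ref{prop:op}, $\vp_s/g_s(n)$ is tempered, with $d=\frac12$.

For eigenvectors $a,b$ of $T^2$, let $\la a|O|b\ra$ be the matrix element of a slab of height $2r$ centred at $O$, divided by the eigenvalues of $T^r$ on $a$ and $b$. It does not depend on $r$. By Lemma \ref{lem:slab}(1), a tempered sequence defines a {\it limit form} $\Phi$ on $V$, with
\be\label{eq:poly}
\|e^{-\ep\cH}\Phi e^{-\ep\cH}\|\leq C\ep^{-d}.
\ee
If the points have distinct limiting ordinates, correlations on the cylinder and torus converge to the corresponding matrix elements and traces of products of limit forms.

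The slab of height $tn$ containing $O(x)-O$ is small when $|x|/n$ is small, by \eqref{eq:spec}. So Lemma \ref{lem:prop} shows that, for each $t>0$,
\be\label{eq:cont}
\lim\sup_{|x|\leq\ep n}\|O(x)-O\|_{tn}\longrightarrow0\qquad\text{as }\ep\to0.
\ee
By Lemma \ref{lem:slab}(3), the limiting correlations are therefore continuous on the set of all distinct points.

\begin{proposition}\label{prop:point}
A limit form vanishes between distinct blocks, and is pointlike on each block.
\end{proposition}
\begin{proof}
For a smooth function $f=\sum f_ke^{ikx}$ put $\cH(f)=\sum f_k\cH_k$. Let $f$ be real, with small support not containing $0$. The observable $X=\cH(f)$ lies in a box of radius $r\asymp n$, disjoint from the box of the same size about $0$. Put $X_\ep=X(i\ep n)-X(-i\ep n)$.

The slab which defines $\|X_\ep\|_r^2$ is an alternating sum of four terms $T^aX'T^bX''T^{a'}$. Here $b\leq2\ep n$, and $X',X''$ are $X$ and its mirror image in some order; these two operators commute. By Proposition \ref{prop:me}(1),(3) and dominated convergence, the four terms have the same limit in Hilbert-Schmidt norm as $n\to\infty$ and then $\ep\to0$. So $\|X_\ep\|_r\to0$ in this double limit.

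By Lemma \ref{lem:slab}(1), $\la a|X_\ep O|b\ra\to0$. This says that $\cH(f)\Phi=\Phi\cH(f)$. By \eqref{eq:poly} and the energy bounds for the Virasoro algebra \cite{GW}, the relation extends to the smooth vectors of any two summands. So $\Phi$ intertwines the Lie algebra generated by all $\cH(f)$ with $f$ supported away from $0$.

On a summand, $\cH(f)=L(f)+\bar L(f)+Bf_0$, where $L(f)=\sum f_kL_k$ and $\bar L(f)=\sum f_k\bar L_{-k}$. Also $[\cH(f),\cH(g)]=i(L-\bar L)(fg'-f'g)$. Every function supported away from $0$ has the form $fg'-f'g$ with such $f,g$. Hence $\Phi$ intertwines $L(f)+\frac12Bf_0$, and likewise for $\bar L$. Taking commutators again, we find that it intertwines the scalars
\[
\sum_k\Big(\frac c{12}(k^3-k)-Bk\Big)f_kg_{-k}.
\]
So it vanishes unless the two summands have the same $c$ and $B$.

Within a block, $[\omega(z),\Phi]$ is thus a distribution on the circle supported at $z=1$. By \eqref{eq:poly}, $\la a|[L_k,\Phi]|b\ra=O(|k|^{d+2})$, so its order is at most $d+2$. The same holds for $\bar\omega$.
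\end{proof}

On a given block, let $\cL$ be the module of pointlike forms generated by all limit forms, as in (F2). It is closed under adjoints. Write $\Phi(z)$ for the translate of $\Phi$ to the point $z$ of the cylinder $\C/\Z$.

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item Any $\Phi,\Phi'\in\cL$ are mutually local. That is, the matrix elements of $\Phi(z)\Phi'(0)$ and $\Phi'(0)\Phi(z)$ are analytic continuations of each other across $0<z<1$.
\item Let $\Delta$ be the largest dimension of a component of $\Phi\in\cL$. Then $\|e^{-\ep\cH}\Phi b\|=O(\ep^{-\Delta})$ for all $b$, and this order is attained for some $b$. Some component of dimension $\Delta$ lies in a module with $2(h-\bar h)\in\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both products continue across the interval, by (F1). For limit forms their values on it agree, by \eqref{eq:cont} and Lemma \ref{lem:slab}(1).

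A mode acting on $\Phi$ is given by a rational vector field, which may be chosen to vanish to high order at the position of $\Phi'$. The Ward identity transfers its action to the two external vectors, by the same formula for both orders of the product. So the agreement on the interval extends to $\cL$. Using the modes $L_{-1}$ and $\bar L_{-1}$, we see that all derivatives agree.

(2) Expand $\Phi^*(z)\Phi(0)$ about $z=0$. The most singular terms have order $|z|^{-2\Delta}$, and come from the vacuum channel. There is one such term for each intermediate summand, and each simple module which couples it to $b$ and contains components of dimension $\Delta$. By rigidity of the category, the term is non-zero on the imaginary axis. It is positive there, being the leading term of a squared norm. So no cancellation occurs.

The monodromy of the term about $0$ is $e^{-4\pi i(h-\bar h)}$. The sum is single-valued by (1), so positivity gives $2(h-\bar h)\in\Z$.
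\end{proof}

\subsection{Conformal blocks}
The simple $Q_k(\ell)$-modules now enter directly.

\begin{lemma}\label{lem:irr}
The space $\cB_k$ of conformal blocks for $k$ copies of $L(c_\ell,h_*)$ is zero for odd $k$. For even $k$ it is irreducible under monodromy.
\end{lemma}
\begin{proof}
This module is the fusion product of $X=L(c_\ell,h_{2,1})$ and $X'=L(c_\ell,h_{1,2})$. By the fusion rules, the only simple summand which $X^{\ot k}$ and $X'^{\ot k}$ can share is the vacuum $\mathbf1$. So $\cB_k=\Hom(X^{\ot k},\mathbf1)\ot\Hom(X'^{\ot k},\mathbf1)$.

For even $k$, the two factors are modules for $Q_k(\ell-1)$ and $Q_k(\ell)$. Each contains a non-zero image of the cell module with no through strings. Their dimensions count closed paths starting at height $1$. By the recurrences of \cite[\S6]{ILZ}, these are the dimensions of the simple quotients of those cell modules. So both factors are simple.

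The monodromy of the $j$th point about the next has distinct eigenvalues on the fusion channels, since $h_{1,1},h_{1,3},h_{3,1},h_{3,3}$ are distinct modulo $1$. (For $\ell=4$ only the first two occur.) Hence $e_j\ot1$ and $1\ot e_j$ are polynomials in this monodromy.
\end{proof}

\subsection{Identification of the limit}

\begin{theorem}\label{thm:V}
There is an isomorphism $V\cong\F$ under which $\cH=D-c_\ell/12$ and every limit form is $v(0)$ for a unique $v\in\F$. The limit form of $\vp_2/g_2(n)$ is a positive multiple of $\phi(0)$.
\end{theorem}
\begin{proof}
Let $\cK$ be the block of $\Omega$, and $\Phi$ the limit form of $\vp_2/g_2(n)$.

\smallskip\noindent{\it Step 1: the central charge of $\cK$.}
Average Proposition \ref{prop:op}(3) over $\re x$, and use Proposition \ref{prop:gs}. We see that $\Phi\Omega$ has a non-zero component $u$ with $\cS=0$, whose energy exceeds that of $\Omega$ by $2h_*$. By Proposition \ref{prop:point}, $u\in\cK$.

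Both $\Omega$ and $u$ are primary, since $2h_*<1$. Each has $h=\bar h$, and their weights differ by $h_*$. If $\cK$ has central charge $c_{\ell'}$, then
\[
\frac{a^2-b^2}{4\ell'(\ell'-1)}=\frac3{4\ell(\ell-1)}
\]
for integers $a>b\geq1$. As $\ell'\leq\ell$, we have $\ell'=\ell$, $a=2$ and $b=1$. So $\Omega$ has weight $0$, $u$ has weight $h_*$, and $B=-c_\ell/12$.

\smallskip\noindent{\it Step 2: $\cK\cong\F$.}
For $\Psi\in\cL$ we have $\Psi\Omega=e^{L_{-1}+\bar L_{-1}}w$, and $\Psi\mapsto w$ is a module homomorphism $\cL\to\cK$. By Step 1 and semisimplicity, $\cL$ contains a primary $\Psi$ of weights $(h_*,h_*)$ with $\Psi\Omega\neq0$. Taking a real or imaginary part, we may assume that $\Psi$ is hermitian and has the same two-point function as $\phi$.

By Lemma \ref{lem:loc}(1), the vacuum $k$-point function of $\Psi$ is a monodromy invariant element of $\cB_k\ot\overline{\cB_k}$. By Lemma \ref{lem:irr} and Schur's lemma, it is a multiple of the $k$-point function of $\phi$. Sending two points to one end of the cylinder shows, by induction, that the multiple is $1$.

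The Ward identities determine the correlations with Virasoro modes inserted. The invariant forms on $\cK$ and $\F$ being non-degenerate, the subspace of $\cK$ generated from $\Omega$ by $\Psi$ and these modes is isomorphic to $\F$, with $\Psi$ corresponding to $\phi(0)$. Its trace $Z_\F(t)=Z_\F(1/t)$ satisfies \eqref{eq:cardy}. Hence
\be\label{eq:rem}
Z(t)-Z_\F(t)=O(e^{(\pi c_\ell/6-\eta)/t}).
\ee
A further summand of central charge $c_\ell$ would contribute a term $\asymp e^{\pi c_\ell/6t}$. So $\cK\cong\F$, and all other blocks have $c<c_\ell$.

\smallskip\noindent{\it Step 3: limit forms on $\cK$.}
We use Goddard's uniqueness argument \cite{Go}. Given $\Phi'\in\cL$, choose $v\in\F$ with $v(0)\Omega=\Phi'\Omega$. Then $\Phi'-v(0)$ is pointlike, is local with respect to $\phi$, and kills $\Omega$. So it kills $\phi(z_1)\cdots\phi(z_k)\Omega$ for all $k$, and hence vanishes.

\smallskip\noindent{\it Step 4: $\Phi$ is a multiple of $\phi(0)$ on $\cK$.}
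By \eqref{eq:poly} and Lemma \ref{lem:loc}(2), its components have dimension at most $\frac12$. So $\Phi=\sum b_h\phi_h(0)$, where the $\phi_h$ are primary fields with normalised two-point functions.

Fix $M\geq1$ and let $K$ be large. On the torus with periods $n$ and $m=n/K$, let $\Gamma_K(M)$ be the limiting two-point function of $\vp_2/g_2(n)$ at separation $(M+\frac i2)m$. We compute it in two ways.

Read by rows, it is a trace over $V$, divided by $Z(1/K)$. By \eqref{eq:poly} and H\"older's inequality, the blocks other than $\cK$ contribute to that trace at most $C_\ep K\,(Z-Z_\F)((1-\ep)/K)$, for any small $\ep>0$. By \eqref{eq:rem}, their contribution to $\Gamma_K(M)$ is $O(e^{-\eta K})$. The contribution of $\cK$ is a torus two-point function of $\F$, so by modular invariance
\[
\Gamma_K(M)=\sum_hb_h^2\Big(\frac{\pi K}{\cosh\pi M}\Big)^{4h}+O(e^{-\eta K}).
\]

Read by columns, the lattice expectation is that on the cylinder of circumference $m$, up to $O(e^{-\eta K}g_2(m)^2)$. This follows from Proposition \ref{prop:Z} and Lemma \ref{lem:slab}(1). By Proposition \ref{prop:op}(3), $\lim_{K\to\infty}\Gamma_K(M)/\Gamma_K(1)\asymp e^{-4\pi h_*M}$, uniformly in $M$.

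Hence the largest $h$ with $b_h\neq0$ is $h_*$. Also $b_0=0$, because the two-point function on the cylinder decays. Replacing $\Psi$ by $-\Psi$ if necessary, we have $b_{h_*}>0$.

\smallskip\noindent{\it Step 5: there are no other blocks.}
Let $b$ run over an orthonormal eigenbasis of $V$ adapted to the blocks, and put $u_b(\ep)=\|e^{-\pi\ep\cH}\Phi b\|^2/\|e^{-\pi\ep\cH}\Phi\Omega\|^2$. The denominator is $\asymp\ep^{-4h_*}$. By Proposition \ref{prop:op}(4), for each $t>0$,
\be\label{eq:ub}
\sum_be^{-2\pi(t-\ep)\cE_b}u_b(\ep)\longrightarrow Z(t)\qquad\text{as }\ep\to0.
\ee
For $b\in\cK$ we have $u_b\to1$.

On any other block, every positive weight exceeds $h_*$. So the number $\Delta$ of Lemma \ref{lem:loc}(2) is either $0$ or greater than $2h_*$. Since $u_b$ is bounded by \eqref{eq:ub}, we have $\Delta=0$, and $u_b\to0$ there.

The tails of the sum \eqref{eq:ub} are uniformly small, by \eqref{eq:ub} with $t/2$ in place of $t$. Hence $Z(t)=Z_\F(t)$, and $V=\cK$.
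\end{proof}

\subsection{The field of a tempered sequence}

\begin{theorem}\label{thm:liou}
Each tempered sequence $O$ at scale $n$ has a limit field $v\in\F$, depending linearly on $O$, with the following properties.
\begin{enumerate}
\item On cylinders and tori with periods comparable to $n$, correlations of tempered sequences converge to those of their limit fields in the coordinate $x/n$, at all distinct points.
\item There is a fixed norm on $\F$ such that $\lim\|O\|_{tn}=\|t^{-D}v\|$ for all $t>0$.
\item Every $v\in\F$ is a limit field.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Apply Theorem \ref{thm:V} to the rows of a torus. It gives a field $v$ for $O$, and a field $b\phi$ with $b>0$ for $\vp_2/g_2(n)$, which depend only on the horizontal period. The columns give $v'$ and $b'\phi$, which depend only on the vertical period.

By modular invariance, $b=b'$, and $v-v'$ has zero correlation on the torus with all products of $\phi$. By operator products it has zero correlation with every field. The leading singularity of these two-point functions then shows that $v=v'$. So $v$ is independent of both periods. Convergence at all distinct points follows from \eqref{eq:cont}.

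(3) The set of limit fields is a subspace containing $\phi$. So it suffices to show that if $u,w$ are homogeneous limit fields, of $O$ and $O'$ say, then so is each coefficient $v$ in the expansion $u(z)w=\sum z^a\bar z^bv_{a,b}$.

The monomials are linearly independent, and only finitely many have degree at most that belonging to $v$. So there is a finite combination $\ep^{-a-b}\sum c_iu(\ep z_i)w$ which tends to $v$ in all correlation functions as $\ep\to0$. Consider
\[
\ep^{-a-b}\sum c_i\,O(\ep nz_i)\,O'.
\]
Its seminorms are given by torus correlations of tempered sequences, to which (1) applies. If $\ep\to0$ slowly enough with $n$, we obtain a tempered sequence with limit field $v$.

(2) The correlations of $\phi$ are real and invariant under reflections, which therefore act antilinearly on $\F$. A limit field is determined by its correlations with $\phi$, so mirror images of $O$ converge to mirror images of $v$. By (1), the formula holds with $\|v\|^4$ equal to the corresponding four-point trace on the torus of side $4$. This defines a seminorm, by (3). It is a norm, by Lemma \ref{lem:slab}(1).
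\end{proof}

\section{The filtration.}\label{s:filt}

Theorem \ref{thm:liou} plays the part of a Liouville theorem. We exploit it by the compactness method of homogenisation theory \cite{AL}. For $\Delta\in\Sigma$ define
\[
\cA^\Delta=\{O\in\cA\mid\|O\|_R\leq R^{-\Delta+o(1)}\text{ as }R\to\infty\}.
\]
By Lemma \ref{lem:slab}(2), $\cA^0=\cA$. Choose a complement $U_\Delta$ to $\cA^{\Delta^+}$ in $\cA^\Delta$. Put $U_{\leq\Delta}=\bigoplus_{\Delta'\leq\Delta}U_{\Delta'}$, and let $\Pi$ be the projection of $\cA$ onto $U_{\leq\Delta}$ with kernel $\cA^{\Delta^+}$.

\begin{proposition}\label{prop:filt}
We have $\dim U_\Delta=\dim\F_\Delta$. Let $\Delta<\mu<\Delta^+$, and let $r\leq R$ be sufficiently large powers of $2$. Then, for $u\in U_{\leq\Delta}$ and $O\in\cA_r$,
\begin{gather}
\|u\|_r\leq C(R/r)^\mu\|u\|_R,\label{eq:back}\\
\|\Pi O\|_r\leq C\|O\|_r,\qquad\|O-\Pi O\|_R\leq C(r/R)^\mu\|O\|_r.\label{eq:fwd}
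\end{gather}
\end{proposition}
\begin{proof}
All scales in this proof are powers of $2$. Fix $\mu'$ with $\Delta<\mu'<\mu$. Choose a power $A$ of $2$ such that $\|A^Dv\|\leq\frac12A^{\mu'}\|v\|$ on $\F_{\leq\Delta}$. Say that $O$ is {\it slow at $R$} if $O\in\cA_{R/A}$ and $\|O\|_{R/A}\leq A^{\mu'}\|O\|_R$.

We claim that for some $K$, an observable which is slow at $R,R/A,\dots,R/A^K$ is slow at $AR$. Otherwise, normalise counterexamples for $K=1,2,\dots$ by $\|O\|_R=1$. They form a tempered sequence at scale $R$, with $d=\mu'$. By Theorem \ref{thm:liou}(2), its limit $v$ lies in $\F_{\leq\Delta}$ and satisfies $1=\|v\|\geq A^{\mu'}\|A^{-D}v\|$. This contradicts the choice of $A$.

By Theorem \ref{thm:liou}(3), there are tempered sequences converging to a basis of $\F_{\leq\Delta}$. At a suitable large scale, their terms span a space $U$ of dimension $\dim\F_{\leq\Delta}$, on which the seminorm is a norm and whose elements are all slow at $K+1$ consecutive scales. By the claim they remain slow. So $U$ satisfies \eqref{eq:back}, with exponent $\mu'$. Hence any sequence in $U$ with bounded $\|\cdot\|_n$ is tempered at scale $n$. Passage to the limit field is isometric, so these limits fill $\F_{\leq\Delta}$, by a count of dimensions.

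Let $[O]_R$ be the distance from $O$ to $U$ in $\|\cdot\|_R$. We next show that
\be\label{eq:exc}
[O]_R\leq C(r/R)^\mu[O]_r\qquad(O\in\cA_r).
\ee
If this fails, take counterexamples with $C\to\infty$, choosing $R$ so that $\rho^\mu[O]_\rho$ is greatest on $[r,R]$ at $\rho=R$. Then $R/r\to\infty$, by Lemma \ref{lem:slab}(2). Subtracting an element of $U$ and rescaling, we may assume $\|O\|_R=[O]_R=1$.

Let $u_\rho\in U$ be nearest to $O$ at scale $\rho$, with $u_R=0$. Then $\|u_\rho-u_{2\rho}\|_{2\rho}\leq C(R/\rho)^\mu$. Summing these differences, using \eqref{eq:back} for $U$ and $\mu'<\mu$, gives $\|O\|_\rho\leq C(R/\rho)^\mu$. So $O$ is tempered at scale $R$, with limit in $\F_{\leq\Delta}$. This is also the limit of a sequence in $U$, so $[O]_R\to0$, a contradiction.

Now let $O\in\cA_r$ be arbitrary, with nearest points $u_\rho$. By \eqref{eq:exc}, for $\rho\geq R\geq r$,
\[
\|u_{2\rho}-u_\rho\|_R\leq C(\rho/R)^{\mu'}(r/\rho)^\mu\|O\|_r.
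\]
So $u_\rho$ converges in $U$, and \eqref{eq:fwd} holds with its limit in place of $\Pi O$. The argument applies to every $\mu\in(\mu',\Delta^+)$. Hence $U$ is a complement to $\cA^{\Delta^+}$, which gives the dimensions.

Finally, the projection $U\to U_{\leq\Delta}$ changes each vector by an element of $\cA^{\Delta^+}$, which decays faster than every non-zero element of $U$. So the estimates pass to $U_{\leq\Delta}$.
\end{proof}

We take $U_0=\C1$. By Theorems \ref{thm:V} and \ref{thm:liou}(2), we may also take $U_{2h_*}=\C\vp_2$.

\begin{corollary}\label{cor:filt}
\begin{enumerate}
\item If $u\in U_\Delta$ is non-zero, then $\|u\|_R=R^{-\Delta+o(1)}$. A sequence in $U_\Delta$ with bounded $\|\cdot\|_n$ is tempered at scale $n$, with limit in $\F_\Delta$.
\item Theorem \ref{thm:liou}(1) holds also in the plane.
\item Let $O\in\cA$. Suppose that $\la a|O|\Omega\ra=O(n^{-\mu})$ for all eigenvectors $a$ with $\cE_a$ bounded and $\cS_a\neq0$. Then $\|O-\E O\|_R\leq R^{-\mu+o(1)}$.
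\end{enumerate}
\end{corollary}
\begin{proof}
(1) Use \eqref{eq:back} for $\Delta$, \eqref{eq:fwd} for its predecessor, and Theorem \ref{thm:liou}(2).

(2) For $\Delta=0$ we have $\Pi X=\E X$, by Lemma \ref{lem:slab}(3). Let $X\in\cA_{Cn}$ be a product of translated tempered sequences. By \eqref{eq:fwd} and Lemma \ref{lem:slab}(3), $|\E_{Kn}X-\E X|\leq CK^{-\eta}$. Let $n\to\infty$ and then $K\to\infty$.

(3) Otherwise $O-\E O$ lies in $\cA^\Delta\setminus\cA^{\Delta^+}$ with $0<\Delta<\mu$. Divided by its seminorm at scale $n$, it has a non-zero limit $v\in\F_\Delta$, and $v(0)\Omega$ is invariant under horizontal translation. Thus $(L_{-1}+\bar L_{-1})v=0$. By unitarity this forces $\Delta=0$, a contradiction.
\end{proof}

\section{Scale invariance.}\label{s:scale}

So far the normalisations are known only up to factors $r^{o(1)}$. To remove these, we prove a lattice Ward identity for dilations. Its error is smaller by a power of $r$, because the trace of the stress tensor lies deeper in the filtration than the tensor itself.

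\subsection{The stress tensor}
Let $\Theta_{22}(x)$ be the insertion of $\sh$ in the row through the vertex $x$, and let $\Theta_{11}$ be its image under reflection in the diagonal. Let $\Theta_{12}=\Theta_{21}$ be $\pm i$ times the differentiated tile, which is invariant under that reflection. With a suitable sign, \eqref{eq:suth} and its reflection read
\be\label{eq:cons}
\nabla_1\Theta_{1j}+\nabla_2\Theta_{2j}=0\qquad(j=1,2),
\ee
where the $\nabla_i$ are centred differences of step $1$. These identities hold in every correlation whose other observables lie beyond a fixed distance.

Average each $\Theta_{ij}$ over the translations by $(a-2,b-2)$, with weights $2^{-8}\binom4a\binom4b$. Then subtract its mean, which is now constant. We keep the notation, and \eqref{eq:cons} still holds. Put $\Theta=\Theta_{11}+\Theta_{22}$.

\begin{lemma}\label{lem:theta}
Each $\Theta_{ij}(x)$ lies in $\cA^2$, and $\Theta(x)\in\cA^{2^+}$.
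\end{lemma}
\begin{proof}
We apply Corollary \ref{cor:filt}(3). Each eigenvector in $P_n^\circ$ which concerns us is a sum of two joint eigenvectors in $P_n$, with opposite signs $\sigma$. So let $a,b$ be joint eigenvectors of bounded energy, with $k=\cS_b-\cS_a\neq0$.

If $\sigma_a\neq\sigma_b$, the averaging makes all the matrix elements $O(n^{-4})$. Otherwise $|\la a|\Theta_{22}|b\ra|\leq Cn^{-2}|\la a,\cH_kb\ra|=O(n^{-2})$, and \eqref{eq:cons} gives the same bound for the other components. It also gives $\nabla_2^2\Theta_{22}=\nabla_1^2\Theta_{11}$. By \eqref{eq:eig}, therefore,
\[
\la a|\Theta|b\ra=\Big(1-\frac{(\cE_a-\cE_b)^2}{k^2}+O(1/n)\Big)\la a|\Theta_{22}|b\ra.
\]
This is $O(n^{-2-\eta})$ by Proposition \ref{prop:me}(2).
\end{proof}

\subsection{The Ward identity}

\begin{proposition}\label{prop:ward}
Each $U_\Delta$ has an endomorphism $\sD$ with the following property. Let $O_i\in U_{\Delta_i}$, let $z_1,\dots,z_k\in2\Z^2$ be distinct, and put $G_r(O_1,\dots,O_k)=\E\prod O_i(rz_i)$ for $r\in\N$. Then
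\be\label{eq:ward}
r(G_{r+1}-G_r)(O_1,\dots,O_k)=-\sum_iG_r(O_1,\dots,\sD O_i,\dots,O_k)+O(r^{-\sum\Delta_i-\eta}).
\ee
\end{proposition}
\begin{proof}
For a compactly supported vector field $\xi$, put $W(\xi)=\sum_x\sum_{i,j}\nabla_i\xi_j\,\Theta_{ij}$. By \eqref{eq:cons}, $W(\xi)$ has zero correlation with any observables near which $\xi$ vanishes.

\smallskip\noindent{\it Translations.}
For $O\in U_\Delta$, let $\partial_jO=-W(\xi)O$, where $\xi$ equals the $j$th unit vector near $O$. On a cylinder we may deform $\xi$ so that it depends only on the ordinate. This gives $\la a|\partial_2O|b\ra=(E_a-E_b)\la a|O|b\ra$.

By \eqref{eq:eig} and Corollary \ref{cor:filt}(3), the observables $\partial_2O$ and $O(2i)-O-2\partial_2O$ have seminorms at most $R^{-\Delta-1+o(1)}$ and $R^{-\Delta-2+o(1)}$ respectively. Reflection in the diagonal gives the same for $\partial_1$. By Lemma \ref{lem:slab}(3), the left side of \eqref{eq:ward} is therefore
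\be\label{eq:transl}
\sum_iG_r(O_1,\dots,(rz_i\cdot\partial)O_i,\dots,O_k)+O(r^{-\sum\Delta_i-\eta}).
\ee

\smallskip\noindent{\it The operator $\sD$.}
Let $\chi$ be smooth, equal to $1$ on $|x|\leq1$ and to $0$ on $|x|\geq2$. For $R$ a large power of $2$, put $\chi_R(x)=\chi(x/R)$ and
\[
\sD_R=\sum_x\chi_R(x)\Theta(x)-W(x\chi_R).
\]
This is a combination, with bounded coefficients, of the $\Theta_{ij}(x)$ with $|x|\asymp R$. Since $x(\chi_{2R}-\chi_R)$ vanishes near $0$, we have $(\sD_{2R}-\sD_R)O=\sum(\chi_{2R}-\chi_R)\Theta\cdot O$. So Lemmas \ref{lem:slab}(3) and \ref{lem:theta} give
\[
\|\sD_RO\|_{16R}\leq R^{-\Delta+o(1)},\qquad\|\sD_{2R}O-\sD_RO\|_{16R}\leq CR^{-\Delta-\eta}.
\]

Apply Proposition \ref{prop:filt} to these increments. Taking $\mu$ close to $\Delta$ and summing over larger scales, we see that $\Pi\sD_RO$ converges to some $\sD O\in U_{\leq\Delta}$, with error $O(R^{-\Delta-\eta})$ at scale $16R$. Summing \eqref{eq:fwd} over smaller scales gives a bound of the same form for $(1-\Pi)\sD_RO$. Hence
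\be\label{eq:DR}
\|\sD_RO-\sD O\|_{16R}\leq CR^{-\Delta-\eta}.
\ee
In particular $\sD O\in\cA^\Delta\cap U_{\leq\Delta}=U_\Delta$.

\smallskip\noindent{\it Dilations.}
Let $X=\prod O_i(rz_i)$. Let $R\asymp r$ be a power of $2$ with $R/r$ small, and let $\rho\gg r$. The vector field
\[
\xi(x)=x\chi_\rho(x)-\sum_i(x-rz_i)\chi_R(x-rz_i)
\]
equals $rz_i$ near $rz_i$. So the sum in \eqref{eq:transl} is $-\E[W(\xi)X]$. On the other hand,
\[
-W(\xi)=\sD_\rho-\sum_i\sD_R(rz_i)-\sum_x\Big(\chi_\rho(x)-\sum_i\chi_R(x-rz_i)\Big)\Theta(x).
\]

The first term has mean zero, so its correlation with $X$ is at most $\rho^{o(1)}\|X-\E X\|_{\eta\rho}$. This tends to $0$ as $\rho\to\infty$. The second term gives the sum in \eqref{eq:ward}, by \eqref{eq:DR}. In the third term, $x$ is at distance at least $R$ from each $rz_i$, so Lemmas \ref{lem:slab}(3) and \ref{lem:theta} give
\[
|\E[\Theta(x)X]|\leq(|x|+r)^{-2-\eta}\,r^{-\sum\Delta_i+o(1)}.
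\]
Summing over $x$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
First take $G_r=G_r(\vp_2,\vp_2)$. It is $r^{-4h_*+o(1)}$ by Corollary \ref{cor:filt}, and $\sD$ is a scalar on $U_{2h_*}$. By \eqref{eq:ward}, $G_{r+1}/G_r=1-2\sD/r+O(r^{-1-\eta})$. Hence $\sD=2h_*$, and $r^{4h_*}G_r$ has a non-zero limit. So $r^{2h_*}\vp_2$ is tempered at scale $r$, with limit $b\phi$ for a constant $b>0$ which is independent of the sequence and of the ultrafilter.

Now fix $\Delta$. As $\phi$ generates $\F$, the dual of $\F_\Delta$ has a basis of functionals
\[
v\mapsto\la v(0)\phi(z_1)\cdots\phi(z_k)\ra,
\]
and by homogeneity we may take $z_i\in2\Z^2$. Define $I_r:U_\Delta\to\F_\Delta$ by requiring that these functionals take on $I_r(O)$ the values
\[
b^{-k}r^{\Delta+2h_*k}\,\E[O\,\vp_2(rz_1)\cdots\vp_2(rz_k)].
\]

Let $O$ be a sequence in $U_\Delta$ with $r^\Delta\|O\|_r$ bounded. By Corollary \ref{cor:filt}(1),(2), for each fixed $t\in\N$ the limit field of $r^\Delta O$ is $\lim I_{tr}(O)$. This holds along all sequences and ultrafilters. Therefore $\|I_r(O)\|\asymp r^\Delta\|O\|_r$ for large $r$, so that $I_r$ is invertible, and
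\be\label{eq:slow}
\|I_r^{\pm1}\|=r^{o(1)},\qquad I_{tr}I_r^{-1}\to1.
\ee

Put $N=\sD-\Delta$. By \eqref{eq:ward}, $I_{r+1}=I_r(1-N/r)+O(r^{-1-\eta})$. Hence $I_{tr}=I_rt^{-N}+O(r^{-\eta})$, and \eqref{eq:slow} gives
\[
I_r\,t^{-N}I_r^{-1}\to1.
\]
Taking $t=2,3$ shows that $N$ is nilpotent. So $r^{\pm N}$ grows only logarithmically, and the recurrence gives $I_rr^N=I+O(r^{-\eta})$ for some $I$. By \eqref{eq:slow}, $I$ is invertible. The last display now gives $I\,2^{-N}I^{-1}=1$, whence $N=0$ and $I_r\to I$.

Let $\iota_\Delta$ be $I$ on $U_\Delta$ and zero on $\cA^{\Delta^+}$. For $O\in\cA^\Delta$, the sequence $r^\Delta O$ is then tempered at scale $r$, with limit field $\iota_\Delta(O)$ along every sequence and ultrafilter. Theorem \ref{thm:liou}(1) and Corollary \ref{cor:filt}(2) complete the proof.\qed

\section{Examples.}

\subsection{Order parameters}

\begin{corollary}\label{cor:op}
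For $2\leq s\leq\ell/2$, the observable $\vp_s$ lies in $\cA^{2h_{s,s}}$, and its image is a non-zero primary field. In particular, let $\ell$ be even. Then for the critical random-cluster model on the square lattice with cluster weight $4\cos^2(\pi/\ell)$, there is $C_\ell>0$ such that
\[
\Pb(0\leftrightarrow x)\sim C_\ell\,|x|^{-(\ell^2-4)/(4\ell(\ell-1))}\qquad\text{as }|x|\to\infty.
\]
\end{corollary}
\begin{proof}
By Proposition \ref{prop:op}, $\vp_s/g_s(n)$ has a non-zero limit field, of dimension at most $\frac12$. This field is homogeneous by Theorem \ref{thm:main}, and hence primary. Its rate of decay along the cylinder shows that its weight is $h_{s,s}$.

For $s=\ell/2$ we have $\lambda=0$, so $\E[\vp_s(0)\vp_s(x)]$ is a constant times $\Pb(0\leftrightarrow x)$. The vertices of the random-cluster lattice form the two cosets of $2\Z^2$ through $0$ and $1+i$. By Corollary \ref{cor:filt}(3), the order parameters at these two points have the same image.
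\end{proof}

\subsection{The cases $\ell=4,5,6$}
Write $\chi_\ell(x)=\sum_\Delta\dim(\cA^\Delta/\cA^{\Delta^+})x^\Delta$. By Theorem \ref{thm:main}, this is the sum of the squares of the characters of the modules $L(c_\ell,h)$.

For $\ell=4$ the odd heights are the spins of the critical Ising model, and
\[
\chi_4(x)=1+x^{1/8}+x+2x^{9/8}+4x^2+\cdots.
\]
Here the theorem gives, in the plane, the correspondence conjectured in \cite{GHP}, provided that observables which decay faster than every power are counted as null.

For $\ell=5$, where the dimensions of the algebras $Q_n(5)$ are Fibonacci numbers \cite{ILZ}, we obtain all the fields of the tricritical Ising model:
\[
\chi_5(x)=1+x^{3/40}+x^{1/5}+x^{7/8}+2x^{43/40}+3x^{6/5}+2x^{15/8}+2x^2+\cdots.
\]

For $\ell=6$ the cluster weight is $3$. Corollary \ref{cor:op} then says that the spin correlation of the critical three-state Potts model is asymptotic to a constant times $|x|^{-4/15}$.

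\subsection{Some speculation}
We have not shown that an observable in $\bigcap_\Delta\cA^\Delta$ has correlations which vanish exactly at large distances. It would be interesting to decide this.

Nor have we treated domains with boundary. One expects the observables on a straight boundary to have graded spaces given by single Virasoro modules, the simple $Q_n(\ell)$-module with $t$ through strings leading to $L(c_\ell,h_{1,t+1})$. The branching rule for $Q_n(\ell)\subset Q_{n+1}(\ell)$ should then become fusion with $L(c_\ell,h_{1,2})$.

\begin{thebibliography}{DKLM}
\bibitem[ABK]{ABK} D. Adame-Carrillo, D. Behzad, K. Kyt\"ol\"a, Fock space of local fields of the discrete GFF and its scaling limit bosonic CFT, arXiv:2404.15490.
\bibitem[Ai]{Ai} M. Aizenman, On the number of incipient spanning clusters, Nucl. Phys. B 485 (1997).
\bibitem[ABF]{ABF} G. Andrews, R. Baxter, P. Forrester, Eight-vertex SOS model and generalized Rogers-Ramanujan-type identities, J. Stat. Phys. 35 (1984).
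\bibitem[AL]{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
\bibitem[Ba]{Ba} R. Baxter, Exactly solved models in statistical mechanics, Academic Press, 1982.
\bibitem[BPZ]{BPZ} A. Belavin, A. Polyakov, A. Zamolodchikov, Infinite conformal symmetry in two-dimensional quantum field theory, Nucl. Phys. B 241 (1984).
\bibitem[Ca]{Ca} J. Cardy, Operator content of two-dimensional conformally invariant theories, Nucl. Phys. B 270 (1986).
\bibitem[CHI]{CHI} D. Chelkak, C. Hongler, K. Izyurov, Correlations of primary fields in the critical Ising model, arXiv:2103.10263.
\bibitem[DV]{DV} C. Destri, H. de Vega, Unified approach to thermodynamic Bethe ansatz and finite size corrections for lattice models and field theories, Nucl. Phys. B 438 (1995).
\bibitem[DLM]{DLM} C. Dong, H. Li, G. Mason, Regularity of rational vertex operator algebras, Adv. Math. 132 (1997).
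\bibitem[DKLM]{DKLM} H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$, arXiv:2603.06268.
\bibitem[DM]{DM} H. Duminil-Copin, I. Manolescu, Planar random-cluster model: scaling relations, arXiv:2011.15090.
\bibitem[DMT]{DMT} H. Duminil-Copin, I. Manolescu, V. Tassion, Planar random-cluster model: fractal properties of the critical phase, arXiv:2007.14707.
\bibitem[DST]{DST} H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\leq q\leq4$, Comm. Math. Phys. 349 (2017).
\bibitem[FQS]{FQS} D. Friedan, Z. Qiu, S. Shenker, Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, Comm. Math. Phys. 107 (1986).
\bibitem[FILS]{FILS} J. Fr\"ohlich, R. Israel, E. Lieb, B. Simon, Phase transitions and reflection positivity I, Comm. Math. Phys. 62 (1978).
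\bibitem[GHP]{GHP} R. Gheissari, C. Hongler, S. C. Park, Ising model: local spin correlations and conformal invariance, Comm. Math. Phys. 367 (2019).
\bibitem[Go]{Go} P. Goddard, Meromorphic conformal field theory, in Infinite-dimensional Lie algebras and groups, World Scientific, 1989.
\bibitem[GW]{GW} R. Goodman, N. Wallach, Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$, J. Funct. Anal. 63 (1985).
\bibitem[HKV]{HKV} C. Hongler, K. Kyt\"ol\"a, F. Viklund, Conformal field theory at the lattice level: discrete complex analysis and Virasoro structure, Comm. Math. Phys. 395 (2022).
\bibitem[Hu]{Hu} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, Commun. Contemp. Math. 10 (2008).
\bibitem[HK1]{HK1} Y.-Z. Huang, L. Kong, Full field algebras, Comm. Math. Phys. 272 (2007).
\bibitem[HK2]{HK2} Y.-Z. Huang, L. Kong, Modular invariance for conformal full field algebras, Trans. Amer. Math. Soc. 362 (2010).
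\bibitem[HL]{HL} Y.-Z. Huang, J. Lepowsky, A theory of tensor products for module categories for a vertex operator algebra I, II, Selecta Math. 1 (1995).
\bibitem[Hus]{Hus} D. Huse, Exact exponents for infinitely many new multicritical points, Phys. Rev. B 30 (1984).
\bibitem[IM]{IM} Y. Ikhlef, A. Morin-Duchesne, Temperley-Lieb modules and local operators for critical ADE models, arXiv:2602.15742.
\bibitem[ILZ]{ILZ} K. Iohara, G. Lehrer, R. Zhang, The Jones quotients of the Temperley-Lieb algebras, arXiv preprint, February 2017.
\bibitem[Jo]{Jo} V. Jones, Index for subfactors, Invent. Math. 72 (1983).
\bibitem[KBP]{KBP} A. Kl\"umper, M. Batchelor, P. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, J. Phys. A 24 (1991).
\bibitem[KP]{KP} A. Kl\"umper, P. Pearce, Conformal weights of RSOS lattice models and their fusion hierarchies, Physica A 183 (1992).
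\bibitem[KS]{KS} W. Koo, H. Saleur, Representations of the Virasoro algebra from lattice models, Nucl. Phys. B 426 (1994).
\bibitem[Le]{Le} G. Lechner, Construction of quantum field theories with factorizing S-matrices, Comm. Math. Phys. 277 (2008).
\bibitem[Li]{Li} H. Li, An analogue of the Hom functor and a generalized nuclear democracy theorem, Duke Math. J. 93 (1998).
\bibitem[MS]{MS} A. Morin-Duchesne, Y. Saint-Aubin, A homomorphism between link and XXZ modules over the periodic Temperley-Lieb algebra, J. Phys. A 46 (2013).
\bibitem[OA]{OA} OpenAI, Square-lattice FK interfaces and nested loops for $1\leq q<4$, preprint, github.com/openai/math, 2026.
\bibitem[OS]{OS} T. Osborne, A. Stottmeister, Conformal field theory from lattice fermions, arXiv:2107.13834.
\bibitem[OSc]{OSc} K. Osterwalder, R. Schrader, Axioms for Euclidean Green's functions II, Comm. Math. Phys. 42 (1975).
\bibitem[Pa]{Pa} V. Pasquier, Operator content of the ADE lattice models, J. Phys. A 20 (1987).
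\bibitem[PS]{PS} V. Pasquier, H. Saleur, Common structures between finite systems and conformal field theories through quantum groups, Nucl. Phys. B 330 (1990).
\bibitem[Su]{Su} B. Sutherland, Two-dimensional hydrogen bonded crystals without the ice rule, J. Math. Phys. 11 (1970).
\bibitem[Wa]{Wa} W. Wang, Rationality of Virasoro vertex operator algebras, Int. Math. Res. Not. (1993).
\bibitem[YY]{YY} C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic spin-spin interactions I, Phys. Rev. 150 (1966).
\bibitem[ZW]{ZW} M. Shokrian Zini, Z. Wang, Conformal field theories as scaling limit of anyonic chains, arXiv:1706.08497.
\end{thebibliography}

\end{document}
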